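\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\def\C{\mathbb{C}} \def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}} \def\P{\mathbb{P}}
\def\g{\mathfrak{g}} \def\h{\mathfrak{h}} \def\ii{\mathrm{i}}
\def\F{\mathcal{F}} \def\W{\mathcal{W}} \def\D{\mathcal{D}} \def\O{\mathcal{O}}
\def\b{\mathbf{b}} \def\sE{\mathsf{E}} \def\sF{\mathsf{F}}
\def\la{\langle} \def\ra{\rangle}
\DeclareMathOperator{\lc}{lc} \DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sol}{Sol}
\newcommand{\qed}{\hfill\mbox{$\square$}\medskip}
\newcommand{\pf}{\noindent{\it Proof. }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\Large\bf Completeness and Monodromy of Hypergeometric Solutions
of KZ and Dynamical Equations at Every Level}
\author{Claude}
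\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Knizhnik--Zamolodchikov (KZ) equations are solved by hypergeometric
integrals \cite{SV}, and their monodromy is described by the $R$-matrix of a
quantum group. Completeness of the integrals and the description of the monodromy
were first known for generic or formal values of the parameter $\kappa$ of the
equations. D.~Kazhdan and G.~Lusztig \cite{KL} treated the monodromy at numerical
values, including rational ones. For finite dimensional modules over a simple Lie
algebra, E.~Looijenga \cite{Lo} and P.~Belkale, P.~Brosnan and S.~Mukhopadhyay
\cite{BBM} realized the KZ connection in twisted cohomology for all $\kappa\ne0$.

G.~Felder, Y.~Markov, V.~Tarasov and A.~Varchenko \cite{FMTV} considered KZ
equations depending on an element $\mu$ of the Cartan subalgebra and found a
compatible system in $\mu$, the dynamical equations. They proved that
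hypergeometric integrals with an exponential factor solve both systems. Their
completeness theorem \cite[Proposition 7.3]{FMTV} assumes that $\kappa$, the
highest weights and the Cartan matrix are generic.

For one point placed at the origin, the dynamical equations define the Casimir
connection. C.~De Concini and V.~Toledano Laredo conjectured that its monodromy is
given by Lusztig's quantum Weyl group operators. When $1/\kappa$ is a formal
variable, this was proved by Toledano Laredo \cite{TL1}, \cite{TL2} for simple Lie
algebras and by A.~Appel and Toledano Laredo \cite{ATL} for symmetrizable
Kac--Moody algebras. It is conjectured in \cite[\S1.2]{ATL} that the equivalence
specializes to irrational $\kappa$. M.~Finkelberg and V.~Schechtman \cite{FS}
proposed a version at roots of unity in terms of vanishing cycles and verified an
example of type $A_2$. For $gl_n$, X.~Xu \cite{X} obtained representations of the
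quantum group with numerical parameter from Stokes matrices.

We prove completeness and compute the monodromy for {\em every} $\kappa\ne0$, for
every symmetrizable Kac--Moody algebra and every tensor product of integrable
highest weight modules. Put $q=e^{\pi\ii/\kappa}$. Unless $\kappa$ is a negative
rational number, the hypergeometric integrals give an isomorphism from the tensor
product of Weyl modules of Lusztig's quantum group onto the space of all
solutions. Unless $\kappa$ is a positive rational number, the same holds for dual
Weyl modules. The isomorphism takes the quantum Weyl group operators to the
monodromy in $\mu$ and the $R$-matrices to the monodromy in $z$. In particular the
De Concini--Toledano Laredo conjecture holds at all numerical values of the
parameter, with no restriction on the order of $q$. We do not use the formal
theorems, and we do not compare our isomorphism with that of \cite{ATL} or with
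the sheaves of \cite{FS}.

The proof has two parts. The first is a computation of the leading term of an
integral at a wall of the Weyl chamber. It shows that the kernel of the
integration map is a submodule, which settles the case of transcendental $q$. At a
root of unity the Weyl module may be reducible and another argument is needed. We
show that a linear relation among the integrals at $1/\kappa$ persists at
$1/\kappa+2$, $1/\kappa+4,\dots$, and that almost orthonormality of the canonical
basis gives a growth bound which forbids so many zeros.

Several tools are borrowed. The action of a quantum group on integration contours
goes back to \cite{BMP}, \cite{FW}, \cite{V}. Solutions normalized at $z=\infty$
are the fusion operators of \cite{TL2}. Shift operators in $1/\kappa$ are studied
by P.~Etingof and A.~Varchenko \cite{EV}; we need to locate their poles, and do so
with logarithmic complexes, in the spirit of \cite{ESV}, \cite{Lo}, \cite{BFM}.
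The last step is an argument of Carlson's type, as in Selberg's evaluation of his
integral.

Sect.~\ref{s:eq} fixes notation, and Sect.~\ref{s:sol} defines the integrals and
states the results. Sect.~\ref{s:loops} collects their elementary properties. The
two parts of the proof occupy Sect.~\ref{s:wall} and Sect.~\ref{s:level}, and are
put together in Sect.~\ref{s:main}.

\section{Dynamical differential equations and quantum groups}\label{s:eq}

\subsection{The equations}
Let $\g$ be a symmetrizable Kac--Moody algebra with Cartan subalgebra $\h$, simple
roots $\alpha_i$, coroots $\alpha_i^\vee$ and Chevalley generators $e_i,f_i$.
Normalize the invariant form so that the $d_i=(\alpha_i,\alpha_i)/2$ are positive
integers, with $d=1$ for $sl_2$, and let $(\rho,\alpha_i)=d_i$. For a positive root
$\alpha$ put $C_\alpha=\sum_l e^l_{-\alpha}e^l_\alpha$, where $(e^l_{\pm\alpha})$
are dual bases of $\g_{\pm\alpha}$. Thus $C_{\alpha_i}=d_if_ie_i$. Let $\Omega$ be
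the Casimir tensor.

Let $V(\Lambda)$ be the irreducible module of highest weight $\Lambda$, and let
$V=V(\Lambda_1)\otimes\dots\otimes V(\Lambda_n)$. Highest weight vectors are
denoted by $v$. Put
\[ h=1/\kappa,\qquad q^x=e^{\pi\ii hx},\qquad q_i=q^{d_i}. \]
After $\mu$ is replaced by $\kappa\mu$, the KZ and dynamical equations for a
function $u(z,\mu)$ with values in a weight space $V[\nu]$ read
\begin{align}
\frac{\partial u}{\partial z_j}&=\Bigl(\mu^{(j)}
 +h\sum_{k\ne j}\frac{\Omega^{(jk)}}{z_j-z_k}\Bigr)u, && j=1,\dots,n,\label{KZ}\\
\partial_{\mu'}u&=\Bigl(\sum_jz_j\mu'^{(j)}
 +h\sum_{\alpha>0}\frac{\la\alpha,\mu'\ra}{\la\alpha,\mu\ra}C_\alpha\Bigr)u,
 && \mu'\in\h.\label{dyn}
\end{align}
The system is compatible \cite[Corollary 7.4]{FMTV}. Let $\Sol_h[\nu]$ be the
space of its solutions on the convex domain
\[ \D=\{(z,\mu):\ \mathrm{Im}\,z_1>\dots>\mathrm{Im}\,z_n,\quad
\mathrm{Re}\,\la\alpha_i,\mu\ra>0\text{ for all }i\}, \]
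and let $\Sol_h=\bigoplus_\nu\Sol_h[\nu]$. Evaluation at a point of $\D$
identifies $\Sol_h[\nu]$ with $V[\nu]$, holomorphically in $h$.

\subsection{Monodromy operators}
Continue a solution $u$ along a path on which $z_j$ passes to the left of
$z_{j+1}$ and ends just below it. Then interchange these two variables and the two
tensor factors. The result $\sigma_ju$ is a solution for the reordered tensor
product.

Near the $i$th wall write
\begin{equation}\label{zeta}
\mu=\mu^\perp+\zeta\alpha_i^\vee/2,\qquad \la\alpha_i,\mu^\perp\ra=0,\qquad
\la\alpha_k,\mu^\perp\ra>0\ \text{ for }k\ne i .
\end{equation}
Let $\tilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. For $u\in\Sol_h[\nu]$ and small
$\zeta>0$ put
\[ (\tau_iu)(z,\mu)=\zeta^{h(\alpha_i,\nu)}\,\tilde s_i\,u(z,s_i\mu), \]
where $u$ is continued along $\zeta\mapsto e^{\ii\theta}\zeta$,
$0\le\theta\le\pi$. Conjugation by $\tilde s_i$ permutes the $C_\alpha$ with
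$\alpha\ne\alpha_i$, and turns $C_{\alpha_i}$ into $C_{\alpha_i}-(\alpha_i,\nu)$ on
$V[s_i\nu]$. Hence $\tau_iu\in\Sol_h[s_i\nu]$.

If $\g$ is finite dimensional, $n=1$ and $z_1=0$, then
$\tilde u=q^{-(\rho,\nu)/2}\prod_{\alpha>0}\la\alpha,\mu\ra^{h(\alpha,\nu)/2}u$ is
horizontal for the equivariant Casimir connection
\begin{equation}\label{cas}
d-\frac h2\sum_{\alpha>0}\frac{d\alpha}{\alpha}
(e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha),
\end{equation}
and $\tau_i$ becomes $\tilde u(\mu)\mapsto\tilde s_i\tilde u(s_i\mu)$. So the
$\tau_i$ are the usual generators of the monodromy action of the generalized braid
group.

\subsection{Quantum groups}
Here $q$ is an indeterminate; later it is identified with the function
$e^{\pi\ii h}$. Put $[k]_i=(q_i^k-q_i^{-k})/(q_i-q_i^{-1})$ and
$F_i^{(k)}=F_i^k/[k]_i!$. Let $\F(\Lambda)$ be the $\Q(q)$-space whose basis is the
set of monomials $F_{i_1}\cdots F_{i_m}v$, of weight $\Lambda-\sum\alpha_{i_a}$.
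Let $K_i$ act on vectors of weight $\nu$ by $q^{(\alpha_i,\nu)}$. For dominant
integral $\Lambda$ define $E_i$ by
\[ E_iv=0,\qquad [E_i,F_k]=\delta_{ik}(K_i-K_i^{-1})/(q_i-q_i^{-1}). \]
The quotient of $\F(\Lambda)$ by its largest proper graded subspace stable under
all $E_i,F_i$ is the integrable $U_q(\g)$-module $V_q(\Lambda)$. On
$\F=\bigotimes_j\F(\Lambda_j)$ and $V_q=\bigotimes_jV_q(\Lambda_j)$ we use the
coproduct
\begin{equation}\label{cop}
\Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i,\qquad
\Delta E_i=E_i\otimes K_i+1\otimes E_i .
\end{equation}

The bar involution of $V_q(\Lambda)$ fixes the monomials and sends $q$ to $q^{-1}$.
There is a nondegenerate symmetric form on $V_q(\Lambda)$ with $(v,v)=1$ and
$(F_ix,y)=(x,E_iy)$. We use the following results from Lusztig's book \cite{L}.
\begin{itemize}
\item[(Q1)] $V_q(\Lambda)$ and $V(\Lambda)$ have the same weight multiplicities
\cite[33.1.3]{L}.
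\item[(Q2)] The $\Z[q,q^{-1}]$-span of the vectors
$F_{i_1}^{(k_1)}\cdots F_{i_s}^{(k_s)}v$ has a basis $B(\Lambda)$ of bar-invariant
weight vectors, the canonical basis \cite[14.4.11, 19.3]{L}.
\item[(Q3)] If $\b\in B(\Lambda)$ has weight $\Lambda-\lambda$, then
$(\b,\b)\in q^{c'}(1+q^{-1}\Z[q^{-1}])$, where
$c'=(\Lambda,\lambda)-(\lambda,\lambda)/2$. This is \cite[19.3.3]{L}; the form used
there is $q^{-c'}$ times ours.
\end{itemize}
Let $B^*(\Lambda)$ be the dual basis. Specializing the $\Z[q,q^{-1}]$-spans of
$B(\Lambda)$ and $B^*(\Lambda)$ at a number $q$ gives the {\it Weyl module} and the
{\it dual Weyl module}.

The quantum Weyl group operator $T_i$ on $V_q$, denoted by $T''_{i,1}$ in
\cite[5.2]{L}, is determined by
\begin{equation}\label{T}
T_iF_i^{(k)}y=(-1)^{N-k}q_i^{(N-k)(k+1)}F_i^{(N-k)}y
\qquad\text{if }E_iy=0,\ K_iy=q_i^Ny .
\end{equation}
The $R$-matrix composed with the flip is a module map
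$\check R:V_q(\Lambda)\otimes V_q(\Lambda')\to V_q(\Lambda')\otimes V_q(\Lambda)$,
defined over $\Q(q)$ up to the scalar $q^{(\Lambda,\Lambda')}$. It satisfies
\begin{equation}\label{R}
\check R(v\otimes y)=q^{(\Lambda,\wt y)}\,y\otimes v .
\end{equation}
We write $\check R_j$ for its action on the factors $j,j+1$ of $V_q$.

\section{Hypergeometric solutions}\label{s:sol}

Let $U=U_1\otimes\dots\otimes U_n$ be a tensor product of $\g$-modules placed at
the points $z_1,\dots,z_n$. For $t=(t_1,\dots,t_m)$ define a $\g$-equivariant map
$\W_{t,z}:\g^{\otimes m}\otimes U\to U$ by
\[
\W_{t,z}(x_1\otimes\dots\otimes x_m\otimes u)=\sum\prod_{j=1}^n
\frac{(x_{a_1}\cdots x_{a_s})^{(j)}}
{(t_{a_1}-t_{a_2})\cdots(t_{a_{s-1}}-t_{a_s})(t_{a_s}-z_j)}\;u .
\]
The sum is over all distributions of $\{1,\dots,m\}$ into $n$ ordered, possibly
empty, lists, and $(a_1,\dots,a_s)$ is the $j$th list. Give $t_a$ a color $i_a$.
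The {\it weight function} is
$W=\W_{t,z}(f_{i_1}\otimes\dots\otimes f_{i_m}\otimes v^{\otimes n})\in V$.

Put $\wt z_j=\Lambda_j$ and $\wt t_a=-\alpha_{i_a}$. Let $p,p'$ run over these
$n+m$ points. When their imaginary parts are distinct, set
\begin{equation}\label{Phi}
\Phi_h=\exp\Bigl(\sum_p p\,\la\wt p,\mu\ra\Bigr)
\prod_{\mathrm{Im}\,p>\mathrm{Im}\,p'}(p-p')^{h(\wt p,\wt p')},
\qquad 0<\arg(p-p')<\pi .
\end{equation}
A {\it loop} is the counterclockwise boundary of a half-strip
$\{\mathrm{Re}\,t\ge x_0,\ y_-\le\mathrm{Im}\,t\le y_+\}$. Take disjoint loops, one
for each $t_a$, such that every $z_j$ is strictly inside, above or below each
half-strip. On the product of the loops choose the branch of $\Phi_h$ which is
given by \eqref{Phi} when all $t_a$ are on the upper sides. Form the integral
\begin{equation}\label{int}
\prod_{a=1}^m\frac{\Gamma(1+d_{i_a}h)}{2\pi\ii}\ \int\Phi_h\,W\,dt_1\cdots dt_m .
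\end{equation}
For $(z,\mu)\in\D$ the integrand decays exponentially, and the integral without
its prefactor is entire in $h$. By \cite[Theorems 7.1, 7.2 and Corollary 4.4]{FMTV}
it solves \eqref{KZ} and \eqref{dyn}.

Let $x=x_1\otimes\dots\otimes x_n\in\F$ be a monomial. If
$x_j=F_{k_1}\cdots F_{k_s}v$, surround $z_j$ by $s$ nested loops, of colors
$k_1,\dots,k_s$ from the outermost to the innermost. Half-strips belonging to
different $j$ are taken disjoint. Denote the integral \eqref{int} by $I_h(x)$, and
extend $I_h$ to $\F$ by linearity, with $q=e^{\pi\ii h}$. Thus $I_h(x)$ is a
solution which depends meromorphically on $h$.

\begin{theorem}\label{main1}
Let $\Lambda_1,\dots,\Lambda_n$ be dominant integral. Then $I_h$ factors through
$V_q$. Let $\kappa$ be any nonzero complex number.

{\rm(a)} If $\kappa\notin\Q_{<0}$, the solutions
$I_h(\b_1\otimes\dots\otimes\b_n)$, $\b_j\in B(\Lambda_j)$, are holomorphic in $h$
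at $1/\kappa$, and their values there form a basis of $\Sol_{1/\kappa}$.

{\rm(b)} If $\kappa\notin\Q_{>0}$, the same is true with $B^*(\Lambda_j)$ in place
of $B(\Lambda_j)$.
\end{theorem}

\begin{theorem}\label{main2}
For dominant integral $\Lambda_1,\dots,\Lambda_n$ and all $x\in V_q$,
\[ \tau_iI_h(x)=I_h(T_ix),\qquad \sigma_jI_h(x)=I_h(\check R_jx). \]
Hence, for every $\kappa\ne0$, the matrices of $\tau_i$ and $\sigma_j$ in the bases
of Theorem~\ref{main1} are those of $T_i$ and $\check R_j$ at $h=1/\kappa$.
\end{theorem}

Both theorems are proved in Sect.~\ref{s:main}. The solutions in (a) are linear
combinations of convergent integrals. For negative rational $\kappa$, those in (b)
are limits of such combinations as $h\to1/\kappa$.

\begin{corollary}
Let $\g$ be simple and finite dimensional, and $\Lambda$ dominant integral. The
monodromy representation of the generalized braid group defined by \eqref{cas} on
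$V(\Lambda)$ is isomorphic to its representation by the operators $T_i$ at
$q=e^{\pi\ii/\kappa}$ on the Weyl module if $\kappa\notin\Q_{<0}$, and on the dual
Weyl module if $\kappa\notin\Q_{>0}$.
\end{corollary}

\noindent{\it Example.} Let $\g=sl_2$, $n=1$ and $\la\Lambda,\alpha^\vee\ra=N\ne0$.
Up to a factor without zeros or poles, $I_h(Fv)$ is
$\Gamma(1+h)\Gamma(1+Nh)^{-1}fv$. For $N=2$ it vanishes at $\kappa=-2$, while
$I_h(Fv/[2])$ has a pole at $\kappa=2$. So the alternative in Theorem~\ref{main1}
is necessary. For non-integral $N$ the integral can vanish at an irrational
$\kappa$, so integrability cannot simply be dropped.

\section{Weight functions and loops}\label{s:loops}

\subsection{Identities}

\begin{lemma}\label{l:W}
{\rm(a)} For two groups of variables $t,s$ we have
$\W_{(t,s),z}=\W_{s,z}\circ\W_{t,(s,z)}$, where in the last map an adjoint module
is placed at each point $s_b$.

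{\rm(b)} $W$ has no pole at $t_a=t_b$ if $i_a=i_b$. For $sl_2$,
$W=\prod_a\bigl(\sum_jf^{(j)}/(t_a-z_j)\bigr)v^{\otimes n}$.
\end{lemma}
\pf Let $t$ be a single variable, carrying $x\in\g$. The left side of (a) is
rational in $t$, has simple poles and vanishes at infinity. Its residue at $z_j$ is
$\W_{s,z}$ with $u$ replaced by $x^{(j)}u$. Its residue at $s_b$ comes from the
lists in which $x$ is next to the element $x_b$ carried by $s_b$, and is $\W_{s,z}$
with $x_b$ replaced by $[x,x_b]$. This proves (a) for one variable. For
$t=(t_1,t')$, induction gives
\[ \W_{(t,s),z}=\W_{(t',s),z}\W_{t_1,(t',s,z)}
=\W_{s,z}\W_{t',(s,z)}\W_{t_1,(t',s,z)}=\W_{s,z}\W_{t,(s,z)} . \]
Part (b) follows from the case of one variable, since $[f_i,f_i]=0$. \qed

The next two lemmas are standard, cf.\ \cite{FW}, \cite{V}. We prove them to fix
the conventions.

\begin{lemma}\label{l:cop}
Suppose that the loops of a monomial $x_j\otimes\dots\otimes x_k$ around
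$z_j,\dots,z_k$ are enclosed by one more loop, of color $i$, which encloses nothing
else. Whatever the other loops are, \eqref{int} is unchanged if these loops are
replaced by the combination of loops given by $F_i(x_j\otimes\dots\otimes x_k)$.
\end{lemma}
\pf Cut the half-strip of the extra variable $t$ by horizontal lines into
half-strips, the $l$th containing $z_l$ and the loops of $x_l$. The loop of $t$ is
the sum of their boundaries. To reach the upper side of the $l$th one, $t$ passes
to the left of all points $p$ belonging to the factors $j,\dots,l-1$. For these,
$\arg(t-p)=\arg(p-t)+\pi$. So the branch differs from \eqref{Phi} by
$q^{-(\alpha_i,\wt x_j+\dots+\wt x_{l-1})}$, as prescribed by \eqref{cop}. \qed

\begin{lemma}\label{l:R}
If $I_h$ factors through $V_q$ for all orderings of the $\Lambda_j$, then
$\sigma_jI_h(x)=I_h(\check R_jx)$.
\end{lemma}
\pf By \eqref{cop}, the product of the factors $j,j+1$ is spanned by the vectors
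$X(v\otimes y)$, where $X$ is a product of the $F_i$ and $y$ is a monomial.
Represent $X$ by loops enclosing both factors. Inside them $z_j$ can be moved
around the left of the loops of $y$. We obtain the loops of $X(y\otimes v)$, with
the branch multiplied by $q^{(\Lambda_j,\wt y)}$. This agrees with \eqref{R},
since $\check R$ commutes with $X$. \qed

For $0\le k\le N$ put
\[ G(k)=\prod_{j=1}^k\Gamma(1+jh),\qquad
\gamma_{N,k}(h)=q^{-k(N-k+1)}\,\frac{G(k)G(N-k)}{G(N)} . \]

\begin{lemma}\label{l:sel}
Let $\g=sl_2$, $n=1$, $z_1=0$, $\la\Lambda,\alpha^\vee\ra=N\in\Z_{\ge0}$ and
$\la\alpha,\mu\ra=1$. Then $I_h(F^{(k)}v)=\gamma_{N,k}(h)f^kv/k!$ for $k\le N$, and
$I_h(F^{(k)}v)=0$ for $k>N$.
\end{lemma}
\pf Here $W=f^kv/(t_1\cdots t_k)$. The scalar integral is entire in $h$ and $N$,
so we may compute it for $h>0>N$ and collapse the loops onto the positive axis.
When a loop is added around $j$ others, its two sides and the $j+1$ positions of
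the new variable contribute the factor
\[ (q^{2(j-N)}-1)\sum_{l=0}^jq^{2l}=2\ii\,q^{2j-N}[j+1]\sin\pi h(j-N). \]
The Laguerre form of Selberg's integral \cite[Ch.~8]{AAR} is
\[ \int_{t_1>\dots>t_k>0}\prod_at_a^{-hN-1}e^{-t_a}\prod_{a<b}(t_a-t_b)^{2h}dt
=\frac1{k!}\prod_{j=0}^{k-1}
\frac{\Gamma(h(j-N))\,\Gamma(1+(j+1)h)}{\Gamma(1+h)} . \]
Multiply these expressions and use $\Gamma(x)\sin\pi x=\pi/\Gamma(1-x)$. \qed

\subsection{Reduction to one tensor factor}

\begin{lemma}\label{l:ode}
Let $A$ be a diagonalizable matrix whose eigenvalues have purely imaginary
differences. Let $B$ be a matrix whose diagonal blocks, with respect to the
eigenspaces of $A$, are scalar, and let $B_0$ be its block diagonal part. The
equation $du/dr=(A+hB/r)u$ has a fundamental solution $Y_h(r)$, entire in $h$, with
the following property. If $Aw=aw$ and $B_0w=bw$, then $Y_hw$ is the only solution
of the form $e^{ar}r^{hb}(w+o(1))$ as $r\to\infty$ in a narrow sector around the
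positive axis.
\end{lemma}
\pf A formal solution $Z(r)e^{rA}r^{hB_0}$, with $Z=\sum Z_kr^{-k}$ and $Z_0=1$,
must satisfy $[A,Z_{k+1}]=-kZ_k-hBZ_k+hZ_kB_0$. The off-diagonal blocks of this
relation determine those of $Z_{k+1}$, and for $k\ge1$ its diagonal blocks
determine those of $Z_k$. So the $Z_k$ exist and are polynomial in $h$. The formal
solution is the asymptotic expansion of a true solution $Y_h$ in a sector around
the positive axis \cite[\S19]{W}.

For bounded $h$, a truncation of $Z$ transforms the coefficient of the equation
into $A+hB_0/r+O(r^{-M})$, with $M$ as large as we wish. On the positive axis,
conjugation by $e^{rA}r^{hB_0}$ has polynomial growth. Hence $Y_h$ is given there
by successive approximations from $+\infty$, which converge uniformly in $h$. So
$Y_h$ is entire in $h$.

If $Y_hw'$ has the stated asymptotics, then $e^{r(A-a)}r^{h(B_0-b)}w'\to w$ in the
sector. Each nonzero eigenvalue of $A-a$ produces exponential growth on one side of
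the axis. Therefore $w'=w$. \qed

\begin{lemma}\label{l:tensor}
Fix $\nu$. There are a point $(z,\mu)\in\D$ and an entire function
$J_h\in GL(V[\nu])$ such that, for $x_1\otimes\dots\otimes x_n$ of weight $\nu$,
\[ I_h(x_1\otimes\dots\otimes x_n)(z,\mu)
=J_h\bigl(I_h(x_1)(0,\mu)\otimes\dots\otimes I_h(x_n)(0,\mu)\bigr). \]
\end{lemma}
\pf Choose real $y_1>\dots>y_n$ and $\mu$ with all $\la\alpha_i,\mu\ra>0$, so
generic that the eigenspaces of $A=\ii\sum y_j\mu^{(j)}$ on $V[\nu]$ are the spaces
$\bigotimes V(\Lambda_j)[\nu_j]$. On the line $z=\ii ry$, equations \eqref{KZ} give
the equation of Lemma~\ref{l:ode} with $B=\sum_{j<k}\Omega^{(jk)}$.

Let the $x_j$ be monomials of weights $\nu_j$, and translate the loops of $x_j$
together with $z_j$. For $|\arg r|\le\pi/4$, points of different tensor factors are
at distance at least $\mathrm{const}\cdot|r|$. By dominated convergence,
$I_h(x_1\otimes\dots\otimes x_n)(\ii ry,\mu)$ equals
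\[ e^{\sum z_j\la\nu_j,\mu\ra}\prod_{j<k}(z_j-z_k)^{h(\nu_j,\nu_k)}
\Bigl(\bigotimes_jI_h(x_j)(0,\mu)+o(1)\Bigr). \]
So we may take $z=\ii y$ and $J_h=Y_h(1)D_h$, where $D_h$ acts on
$\bigotimes V(\Lambda_j)[\nu_j]$ by
$\prod_{j<k}(\ii y_j-\ii y_k)^{h(\nu_j,\nu_k)}$. \qed

\section{Hypergeometric integrals at a wall of the Weyl chamber}\label{s:wall}

From now on the $\Lambda_j$ are dominant integral. In this section $h$ is
{\it generic}, by which we mean that $e^{\pi\ii h}$ is transcendental. Then
$h\notin\Q$, and we extend scalars from $\Q(q)$ to $\C$.

\subsection{Leading coefficients}
Consider functions $u(\zeta)=\sum_{p\in P}\zeta^{hp}u_p(\zeta)$, where
$P\subset\Q$ is finite and the $u_p$ are holomorphic for $|\zeta|\le\zeta_0$. The
numbers $e^{2\pi\ii hp}$ are distinct, so each summand is a fixed linear
combination of the functions $u(e^{2\pi\ii k}\zeta)$, $0\le k<|P|$. Hence
\[ \lc u=\sum_pu_p(0) \]
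is well defined. It is linear and multiplicative. By Cauchy's formula,
\begin{equation}\label{lc}
\lc u=\int_0^{2\pi|P|}u(\zeta_0e^{\ii\theta})\chi(\theta)\,d\theta ,
\end{equation}
where $\chi$ is bounded and depends only on $P,h,\zeta_0$. Thus $\lc$ commutes with
limits, derivatives and integrals in other variables, provided that they are
uniform in $\theta$.

If $\zeta u'=(hC+O(\zeta))u$ has holomorphic coefficients for $|\zeta|\le\zeta_0$,
and $C$ is diagonalizable with rational eigenvalues, the equation is nonresonant.
Then
\begin{equation}\label{frob}
u=H(\zeta)\,\zeta^{hC}\lc u,\qquad H\text{ holomorphic},\quad H(0)=1 .
\end{equation}
This applies to \eqref{dyn} on a line \eqref{zeta}, with $z,\mu^\perp$ fixed and
$C=d_if_ie_i$. We obtain an isomorphism $\lc_i:\Sol_h\to V$.

On any integrable $sl_2$-module define operators $\sE_h,\sF_h$ as follows. If
$ew=0$ and $w$ has weight $N$, put $w_k=\gamma_{N,k}(h)f^kw/k!$ and
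\[ \sF_hw_k=[k+1]w_{k+1},\qquad \sE_hw_k=[N-k+1]w_{k-1},
\qquad w_{-1}=w_{N+1}=0 . \]
These operators commute with all homomorphisms of $sl_2$-modules. Let
$\sE_{i,h},\sF_{i,h}$ be the operators $\sE_{d_ih},\sF_{d_ih}$ for the subalgebra
generated by $e_i,f_i$.

\begin{proposition}\label{p:wall}
For all $x\in\F$,
\[ \lc_iI_h(F_ix)=\sF_{i,h}\lc_iI_h(x),\qquad
\lc_iI_h(E_ix)=\sE_{i,h}\lc_iI_h(x). \]
\end{proposition}

\subsection{Proof of Proposition~\ref{p:wall} for $sl_2$}
Fix $\mu=\alpha^\vee/2$. Rescaling the $t_a$ gives
$I_h(x)(\zeta z,\mu)=\zeta^{hp}I_h(x)(z,\zeta\mu)$ with $p\in\Q$. So we may compute
leading coefficients from the function $\zeta\mapsto I_h(x)(\zeta z,\mu)$. We omit
$\mu$ from the notation.

Let $x$ be a monomial of weight $\nu$. Choose a half-strip $\Pi$ whose interior
contains the loops of $x$ and a disc centered at $0$ containing all $z_j$. Add a
tensor factor $V(-\alpha)$, with highest vector $v_0$, at a point $t$ above $\Pi$.
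Put $U(t,z)=I_h(v_0\otimes x)(t,z)$ and continue it in $t$ to the complement of
$\Pi$. Let $v_0\otimes U^0$ be its component in $v_0\otimes V$. By
Lemmas~\ref{l:W}(b) and~\ref{l:cop},
\begin{equation}\label{Fx}
I_h(Fx)(z)=\frac{\Gamma(1+h)}{2\pi\ii}\int_{\partial\Pi}
\sum_j\frac{f^{(j)}}{t-z_j}\,U^0(t,z)\,dt .
\end{equation}
As in Lemma~\ref{l:tensor}, when $t\to\infty$ with $|\arg t-\pi/2|\le\pi/4$,
\begin{equation}\label{asy}
U(t,z)=e^{-t}t^{-h(\alpha,\nu)}\bigl(v_0\otimes I_h(x)(z)+o(1)\bigr).
\end{equation}

Continuation from $z$ to $e^{\ii\theta}z$ is achieved by dragging the loops of $x$
by an isotopy with compact support inside $\Pi$. Therefore \eqref{Fx} and
\eqref{asy} persist, uniformly for bounded $\theta$. By \eqref{KZ}, the function
$\zeta\mapsto U(t,\zeta z)$ has the form \eqref{frob} with $\zeta_0=1$ and
$C=\sum_{1\le j<k\le n}\Omega^{(jk)}$. Put $\bar U(t)=\lc U(t,\zeta z)$ and
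$\bar u=\lc I_h(x)(\zeta z)$. Formula \eqref{lc} shows three things. First,
$\bar U$ solves the KZ equation in $t$ for the two modules $V(-\alpha)$ and $V$,
placed at $t$ and $0$. Second, it has the asymptotics \eqref{asy} with $\bar u$ in
place of $I_h(x)(z)$. Third,
\begin{equation}\label{Fbar}
\lc I_h(Fx)=\frac{\Gamma(1+h)}{2\pi\ii}\int_{\partial\Pi}f\,\bar U^0(t)\,\frac{dt}t .
\end{equation}
By Lemma~\ref{l:ode}, the first two properties determine $\bar U$ as a linear
function of $\bar u$.

Now $\bar u$ is a sum of vectors $w_k$, with $w\in V$ and $ew=0$. By
Lemma~\ref{l:sel}, the solution corresponding to $w_k$ is
$I_h(v_0\otimes F^{(k)}w)(t,0)$, formed for the submodule generated by $w$. For
this solution the right side of \eqref{Fbar} is $I_h(FF^{(k)}w)(0)=[k+1]w_{k+1}$,
by \eqref{Fx} with $n=1$. This proves the formula for $F$.

By Lemmas~\ref{l:sel} and~\ref{l:tensor}, $I_h$ factors through $V_q$, so
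Lemma~\ref{l:R} applies. Let $y\in V_q$ have weight $N$ and satisfy $Ey=0$. Put
$N_j=\la\Lambda_j,\alpha^\vee\ra$ and
$\epsilon_N=\frac12\bigl(N(N+2)-\sum_jN_j(N_j+2)\bigr)$. The path
$e^{\ii\theta}z$, $0\le\theta\le2\pi$, is the full twist. By the ribbon identity,
the corresponding product of the $\check R_j$ multiplies $y$ by $q^{\epsilon_N}$.
By \eqref{frob}, the same path multiplies $w=\lc I_h(y)$ by $q^{2C}$. On the
isotypic component of $V$ of highest weight $N'$ we have $2C=\epsilon_{N'}$. Since
$h\notin\Q$, the vector $w$ lies in the component $N'=N$, and so $ew=0$. The
formula for $F$ gives $\lc I_h(F^{(k)}y)=w_k$. Since the vectors $F^{(k)}y$ span
$V_q$ and $EF^{(k)}y=[N-k+1]F^{(k-1)}y$, the formula for $E$ follows. \qed

\subsection{Proof of Proposition~\ref{p:wall} in general}
We integrate first over the variables of color $i$, and treat the others as marked
points for $sl_2$. For a monomial $x$ in one tensor factor define $x^\flat$ by
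\[ v^\flat=v,\qquad (F_ix)^\flat=Fx^\flat,\qquad
(F_kx)^\flat=v\otimes x^\flat\quad(k\ne i). \]
It lies in a tensor product of spaces $\F$ for $sl_2$ with parameter $q_i$. The
factor created by $F_k$ has highest weight $-\la\alpha_k,\alpha_i^\vee\ra\ge0$.
Extend the definition to tensor products factor by factor. Since
$E(v\otimes y)=v\otimes Ey$, induction gives
\begin{equation}\label{flat}
(F_ix)^\flat=Fx^\flat,\qquad (E_ix)^\flat=Ex^\flat\qquad(x\in\F).
\end{equation}

Let $x\in\F$ be a monomial and let $s=(s_b)$ be its variables of colors other than
$i$. If $s_b$ has color $k$, place at $s_b$ the $sl_2$-submodule of $\g$ generated
by $f_k$. It is irreducible, with highest vector $f_k$ of weight
$-\la\alpha_k,\alpha_i^\vee\ra$. At $z_j$ place the $sl_2$-submodule generated by
$v$. Decompose all weights into components parallel and orthogonal to $\alpha_i$.
On the line \eqref{zeta}, $\Phi_h$ is then the product of the function
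$\Phi_{d_ih}$ for $sl_2$ and a function $\Theta(s)$. The latter is independent of
$\zeta$ and of the variables of color $i$. It is $O(e^{-\delta|s|})$ on the loops,
with $\delta>0$ depending on $\mu^\perp$. Absorbing constants into $\Theta$, we get
from Lemma~\ref{l:W}(a)
\begin{equation}\label{fub}
I_h(x)=\int\Theta(s)\,\W_{s,z}\,
I^{sl_2}_{d_ih}(x^\flat)(s,z;\zeta)\;ds .
\end{equation}
Indeed, when the $s_b$ are on the upper sides of their loops, Lemma~\ref{l:cop}
identifies the inner integral with $I^{sl_2}_{d_ih}(x^\flat)$. For other $s$ it is
the analytic continuation of that function. Formula \eqref{fub} holds for $F_ix$
and $E_ix$ with the same $\Theta$ and the same loops for $s$.

At a small $\zeta=\zeta_0>0$, the inner integral is bounded by a polynomial in
$|s|$ times $e^{C_1\zeta_0|s|}$. It satisfies the dynamical equation for $sl_2$,
\[ \zeta\,\partial_\zeta u=\Bigl(d_ih\,fe
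+\frac\zeta2\sum_{p\in\{s,z\}}p\,(\alpha^\vee)^{(p)}\Bigr)u . \]
By Gronwall's inequality, a bound of the same kind, with $C_2$ in place of $C_1$,
holds near the path $\zeta_0e^{\ii\theta}$, $0\le\theta\le2\pi|P|$. Here $P$
contains the exponents of both the inner and the full integral. The set $P$ and
the constants $C_1,C_2$ do not depend on $\zeta_0$ or $s$. Choose $\zeta_0$ so
small that $C_2\zeta_0<\delta$. Then \eqref{fub} converges uniformly near the path,
and by \eqref{lc} we may apply $\lc$ under the integral sign.

The identities already proved for $sl_2$ continue analytically in $s$. The map
$\W_{s,z}$ is a homomorphism of integrable $sl_2$-modules, so it commutes with
$\sE_{d_ih}$ and $\sF_{d_ih}$. The proposition now follows from \eqref{flat}. \qed

\subsection{Generic level}
Let $S$ be the symmetric form on $V(\Lambda)$ with $S(v,v)=1$ and
$S(f_ix,y)=S(x,e_iy)$. Part (b) below is a form of the twisted period relations of
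K.~Cho and K.~Matsumoto \cite{CM}.

\begin{corollary}\label{c:gen}
Let $n=1$, $z_1=0$, and let $h$ be generic.

{\rm(a)} $I_h$ induces an isomorphism $V_q(\Lambda)\otimes_{\Q(q)}\C\to\Sol_h$.

{\rm(b)} $S(I_h(x),I_{-h}(\bar y))=(x,y)$ for $x,y\in V_q(\Lambda)$.
\end{corollary}
\pf The kernel of $I_h$ is graded and does not contain $v$. By
Proposition~\ref{p:wall} it is stable under all $E_i,F_i$. So the image of $I_h$
maps onto $V_q(\Lambda)\otimes\C$. By (Q1), the weight spaces of the latter have
the same dimensions as those of $\Sol_h$. This proves (a).

The $C_\alpha$ are symmetric for $S$. Hence $S(u,u')$ is constant for
$u\in\Sol_h$, $u'\in\Sol_{-h}$, and so it equals $S(\lc_iu,\lc_iu')$. The
reflection formula for $\Gamma$ gives
\[ \gamma_{N,k}(h)\gamma_{N,k}(-h)\binom Nk=\frac{[N]!}{[k]!\,[N-k]!} . \]
For $sl_2$-highest vectors $w,w'$ of weight $N$ we have
$S(f^kw/k!,f^kw'/k!)=\binom NkS(w,w')$, and different isotypic components are
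orthogonal. It follows that $\sF_{i,h}$ is adjoint to $\sE_{i,-h}$. By
Proposition~\ref{p:wall}, for monomials $x,y$,
\[ S(I_h(F_ix),I_{-h}(y))=S(I_h(x),I_{-h}(E_iy)). \]
Since $E_iy$ is bar-invariant, (b) follows by induction on the length of $x$ and
linearity. \qed

\section{Dependence on the level}\label{s:level}

Let $n=1$ and $z_1=0$. Fix $\mu$ with all $\la\alpha_i,\mu\ra>0$, and let $I_h(x)$
stand for the value of the solution at $\mu$. Fix a weight $\nu=\Lambda-\lambda$ of
$V(\Lambda)$, where $\lambda=\sum_{a=1}^m\alpha_{i_a}\ne0$. Then $\Phi_h$ is, up to
a constant, a branch of $e^{-\ell}\varphi^h$, and $\Phi_{h+2}=\varphi^2\Phi_h$,
where
\[ \ell=\sum_a\la\alpha_{i_a},\mu\ra t_a,\qquad
\varphi=\prod_at_a^{-(\Lambda,\alpha_{i_a})}
\prod_{a<b}(t_a-t_b)^{(\alpha_{i_a},\alpha_{i_b})} . \]
The rational function $\varphi$ is homogeneous of degree $-c$, where
$c=c'+(\rho,\lambda)$ and $c'$ is as in (Q3). By \cite[Proposition 11.4]{K},
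$c'\ge0$. Hence $c>0$.

\subsection{The shift operator}
Fix $h_0\notin\Q_{\le0}$, and let $\O$ be the ring of rational functions of $h$
regular at $h_0$. Let $X\subset\C^m$ be the complement of the hyperplanes $t_a=0$
and $t_a=t_b$. Let $\mathcal A$ be the span of the $m$-fold products of the forms
$d\log t_a$, $d\log(t_a-t_b)$. For regular $m$-forms on $X$ with coefficients in
$\O$, write $\xi\equiv\xi'$ if $\Phi_h(\xi-\xi')=d(\Phi_h\eta)$ for a regular form
$\eta$ on $X$ with coefficients in $\O$. In that case $\Phi_h\xi$ and $\Phi_h\xi'$
have equal integrals over nested loops.

\begin{lemma}\label{l:dR}
For each $\omega\in\mathcal A$ there is $\omega'\in\O\otimes\mathcal A$ with
$\varphi^2\omega\equiv\omega'$.
\end{lemma}
\pf Let $\iota$ be contraction with the Euler field. If $\xi$ is an $m$-form
homogeneous of degree $k\le0$, then $d(\Phi_h\iota\xi)=(k-hc-\ell)\Phi_h\xi$, and
$k-hc$ is a unit of $\O$. So $\varphi^2\omega$ is equivalent to a unit times
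$\psi^2\omega$, where $\psi=\ell^c\varphi$ has degree $0$. If $m=1$, then $\psi$ is
constant and we are done.

Let $m\ge2$. Blow up the edges of the arrangement $t_a=0$, $t_a=t_b$, $\ell=0$ in
$\P^{m-1}$ to obtain a variety $Y$ with a normal crossing divisor $D$. It contains
the affine variety $\P X=X/\C^*$ as an open subset. Let $H$ be the component
$\ell=0$ of $D$. Let $n_E$ be the order of $\psi$ along a component $E$; thus
$n_H=c$. For $B=\sum b_EE$ consider the complex of sheaves
\[ \Omega_B=\bigl(\O\otimes\Omega^\bullet_Y(\log D)(B),\
\nabla=d+h\,d\log\psi\bigr). \]
On $\Omega_B/\Omega_{B-E}$ the residue along $E$ is a homotopy between zero and
multiplication by $hn_E-b_E$, cf.\ \cite[\S2]{EsV}. So
$\Omega_{B-E}\subset\Omega_B$ is a quasi-isomorphism if $h_0n_E\ne b_E$.

Take for $B$ the polar divisor of $\psi^2$. Its components have $n_E<0$. Since
$h_0\notin\Q_{\le0}$, none of the corresponding numbers $h_0n_E$ is a positive
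integer, and $h_0n_H\ne0$. Therefore both inclusions
\[ \Omega_0\supset\Omega_{-H}\subset\Omega_{B-H} \]
are quasi-isomorphisms.

By \cite{ESV}, the sheaves $\Omega^p_Y(\log D)$ have no higher cohomology, and
their sections are spanned by products of the forms $d\log(l/t_1)$, where $l$ runs
over the equations of the hyperplanes. As $hc$ is a unit, the form
$d\log(\ell/t_1)$ can be eliminated modulo $h\,d\log\psi$. So the hypercohomology
$\mathbb H^{m-1}(Y,\Omega_0)$ is spanned over $\O$ by $\iota\mathcal A$. These
forms have top degree and no pole on $H$, so they are sections of $\Omega_{-H}$.
Hence they also span $\mathbb H^{m-1}(Y,\Omega_{B-H})$. This group contains the
class of $\psi^2\iota\omega$. Restricting to the affine set $\P X$, we get
\[ \psi^2\iota\omega-\iota\omega'=\nabla\beta,\qquad
\omega'\in\O\otimes\mathcal A,\quad
\beta\in\O\otimes\Gamma\bigl(\P X,\Omega^{m-2}(\log H)(-H)\bigr). \]
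Pull back to $X$ and multiply by $\Phi_h\,d\log\ell$. Since
$d\log\ell\wedge\iota\xi=\xi$ for every $m$-form $\xi$,
\[ \Phi_h(\psi^2\omega-\omega')=-d(\Phi_h\,d\log\ell\wedge\beta). \]
The twist by $-H$ makes $d\log\ell\wedge\beta$ regular on $X$. \qed

\begin{proposition}\label{p:shift}
There is a function $A(h)\in\mathrm{End}\,V(\Lambda)[\nu]$, holomorphic at $h_0$,
such that $I_{h+2}(x)=A(h)I_h(x)$ for all $x$ of weight $\nu$.
\end{proposition}
\pf Let $L$ be the component of degree $\lambda$ of the free associative algebra
on the $f_i$, and let $\pi:L\to V(\Lambda)[\nu]$ be the action on $v$. Then
$W=\pi\widetilde W$, where
\[ \widetilde W=\sum_{\sigma\in S_m}w_\sigma\,
f_{i_{\sigma(1)}}\cdots f_{i_{\sigma(m)}},\qquad
w_\sigma=\frac1{(t_{\sigma(1)}-t_{\sigma(2)})\cdots
(t_{\sigma(m-1)}-t_{\sigma(m)})\,t_{\sigma(m)}} . \]
Define $\widetilde I_h$ by \eqref{int} with $\widetilde W$ in place of $W$. At
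$h=0$, taking residues from the innermost loop outwards gives
\begin{equation}\label{zero}
\widetilde I_0(F_{k_1}\cdots F_{k_m}v)=f_{k_1}\cdots f_{k_m}.
\end{equation}
So, for $h$ outside a discrete set, $\widetilde I_h$ takes the monomials to a basis
of $L$.

The forms $w_\sigma dt$ are a basis of $\mathcal A$ \cite{SV}. Hence the components
of $\widetilde W$ span those combinations of the $w_\sigma$ which are invariant
under color preserving permutations. These permutations fix $\ell$ and
$\varphi^2$. Apply Lemma~\ref{l:dR} to the components of $\widetilde W\,dt$,
symmetrize and integrate. The quotient of the prefactors in \eqref{int} at $h+2$
and at $h$ is a polynomial. We obtain
$\widetilde I_{h+2}(x)=\widetilde A(h)\widetilde I_h(x)$ with
$\widetilde A\in\O\otimes\mathrm{End}\,L$. This holds for monomials, and so for all
$x$, because $q$ has period $2$.

Let $h$ be generic and such that $\widetilde I_h$ is invertible. By
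Corollary~\ref{c:gen}(a), the maps $\pi\widetilde I_h$ and
$\pi\widetilde I_{h+2}$ have the same kernel. So $\widetilde A(h)$ preserves
$\ker\pi$. By continuity this holds for all $h$ near $h_0$, and $\widetilde A$
induces $A$. \qed

\subsection{Growth in a half-plane}

\begin{proposition}\label{p:growth}
Let $\b\in B(\Lambda)$ have weight $\nu$. Then $I_h(\b)$ has no poles outside
$\Q_{<0}$. The function
\[ g_\b(h)=\Gamma(1+h)^{c'}q^cI_h(\b) \]
is $O(e^{C|h|})$ for $\mathrm{Re}\,h\ge0$, and has at most polynomial growth on the
imaginary axis.
\end{proposition}
\pf By (Q2), it suffices to prove the first two assertions for
$x=F_{j_1}^{(k_1)}\cdots F_{j_s}^{(k_s)}v$. The poles of $I_h(x)$ come from the
factors $\Gamma(1+d_ih)$ and $1/[k]_i!$, so they are rational and nonzero.

Let $\mathrm{Re}\,h>0$. By Lemma~\ref{l:W}(b), the integrand stays bounded when two
variables of the same color meet. So the $k$ loops of a factor $F_i^{(k)}$ can be
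moved onto a single loop. An ordering of the $k$ variables along this loop with $l$
inversions contributes $q_i^{2l}$ times the integral for the standard ordering. The
sum of these factors is $q_i^{k(k-1)/2}[k]_i!$. Therefore $I_h(x)$ is a power of
$q$ times the integral \eqref{int} over $s$ nested loops, with the variables
ordered on each loop. This is holomorphic for $\mathrm{Re}\,h>0$.

Put $r=1+|h|$. By homogeneity, $I_h(x)$ is $r^{-hc}$ times the same integral with
$\mu$ replaced by $r\mu$. On the loops, the arguments of all $t_a$ and $t_a-t_b$
are bounded. Different loops are at a positive distance from each other and from
$0$. Hence the new integrand is bounded by $(C\prod_ae^{-\delta|t_a|})^r$ for some
$\delta>0$, and its integral is $e^{O(r)}$ at most. Also
$|\Gamma(1+dh)|\le e^{O(r)}r^{d\,\mathrm{Re}\,h}$ for fixed $d>0$. Since
$c'+\sum_ad_{i_a}=c$, the powers of $r$ cancel. This gives the exponential bound,
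which extends to $\mathrm{Re}\,h=0$ by continuity.

For the last assertion let $x$ be a monomial, and choose its loops symmetric about
the real axis. When all variables are on the lower sides, the arguments of the
factors in \eqref{Phi} lie in $(\pi,2\pi)$. For the complex conjugate branch they
lie in $(-\pi,0)$. The exponents of these factors add up to $-hc$. Hence
$u(h)=e^{\pi\ii hc}I_h(x)$ satisfies $\overline{u(h)}=u(\bar h)$.

The vector $\b$ is a combination of monomials with bar-invariant coefficients in
$\Q(q)$, so the same identity holds for $u(h)=e^{\pi\ii hc}I_h(\b)$. For imaginary
$h$, Corollary~\ref{c:gen}(b) and continuity give
\[ S\bigl(u(h),\overline{u(h)}\bigr)=S(u(h),u(-h))=(\b,\b). \]
The form $S$ is positive definite on the real span of the vectors
$f_{k_1}\cdots f_{k_m}v$ \cite[Theorem 11.7]{K}. The Laurent polynomial $(\b,\b)$
is invariant under $q\mapsto q^{-1}$, and has degree $c'$ by (Q3). Thus
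$u(h)=O(e^{\pi c'|h|/2})$ on the imaginary axis. There
$|\Gamma(1+h)|^2=\pi|h|/\sinh\pi|h|$, so $g_\b$ has polynomial growth. \qed

\section{Main theorems}\label{s:main}

\noindent{\bf Proof of Theorem~\ref{main1}.}
By Lemma~\ref{l:tensor} it suffices to treat $n=1$. Generic $h$ are dense, so
Corollary~\ref{c:gen}(a) shows that $I_h$ factors through $V_q(\Lambda)$. There is
nothing to prove in weight $\Lambda$. Fix another weight $\nu$, and use the
notation of Sect.~\ref{s:level}.

(a) Let $h_0=1/\kappa\notin\Q_{\le0}$. By Proposition~\ref{p:growth}, the
$I_h(\b)$ are holomorphic at $h_0$. By (Q1) we need only show that their values are
linearly independent. Suppose that $\sum_\b x_\b I_{h_0}(\b)=0$ with $x_\b\in\C$,
and put $g=\sum_\b x_\b g_\b$. None of the points $h_k=h_0+2k$, $k\ge0$, is in
$\Q_{\le0}$. By Proposition~\ref{p:shift} and induction, $g(h_k)=0$ for all $k$.

By Proposition~\ref{p:growth}, for large $C$ and $M$ the function
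$e^{-Ch}(1+h)^{-M}g(h)$ is bounded on the imaginary axis and on the positive real
axis, and it has exponential type in the right half-plane. By the
Phragm\'en--Lindel\"of principle in the two quadrants, it is bounded in that
half-plane. The zeros $a_k$ of a nonzero bounded holomorphic function there satisfy
the Blaschke condition $\sum\mathrm{Re}\,a_k/(1+|a_k|^2)<\infty$. The points $h_k$
violate it. Hence $g=0$. Evaluating at a generic $h$ and using
Corollary~\ref{c:gen}(a), we find that all $x_\b$ vanish.

(b) Let $h_0=1/\kappa\notin\Q_{\ge0}$. By (a), the vectors $I_{-h}(\b)$,
$\b\in B(\Lambda)$, form a basis which is holomorphic near $h_0$. By
Corollary~\ref{c:gen}(b), the vectors $I_h(\b^*)$, $\b^*\in B^*(\Lambda)$, form the
dual basis with respect to the nondegenerate form $S$ when $h$ is generic. So they
too extend to a holomorphic basis near $h_0$. \qed

\noindent{\bf Proof of Theorem~\ref{main2}.}
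The formula for $\sigma_j$ is Lemma~\ref{l:R}. Both sides of the formula for
$\tau_i$ are meromorphic in $h$, so let $h$ be generic. By \eqref{frob} and the
definition of $\tau_i$,
\[ \lc_i(\tau_iu)=\tilde s_i\,q_i^{f_ie_i}\lc_iu . \]
Let $y\in V_q$ be a weight vector with $E_iy=0$ and $K_iy=q_i^Ny$, and put
$w=\lc_iI_h(y)$. By Proposition~\ref{p:wall}, $e_iw=0$ and
$\lc_iI_h(F_i^{(k)}y)=w_k$, where $w_k=\gamma_{N,k}(d_ih)f_i^kw/k!$. We have
\[ f_ie_iw_k=k(N-k+1)w_k,\qquad
\tilde s_i\frac{f_i^kw}{k!}=(-1)^{N-k}\frac{f_i^{N-k}w}{(N-k)!} . \]
The quotient of gamma functions in $\gamma_{N,k}$ is symmetric under
$k\mapsto N-k$. Hence
\[ \lc_i\bigl(\tau_iI_h(F_i^{(k)}y)\bigr)
=(-1)^{N-k}q_i^{(N-k)(k+1)}w_{N-k}=\lc_iI_h(T_iF_i^{(k)}y) \]
by \eqref{T}. Since $\lc_i$ is injective, the formula follows. The matrices of
$\tau_i$ and $\sigma_j$ in a holomorphic basis of solutions are holomorphic in $h$,
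so the identities specialize to $h=1/\kappa$. \qed

\noindent{\bf Remark.} Formula \eqref{zero} and Lemma~\ref{l:tensor} do not use
integrability. They show that, for arbitrary fixed highest weights, the integrals
$I_h(x)$ span $\Sol_h[\nu]$ for all $h$ outside a discrete set. We do not determine
this set for non-integrable modules.

\end{document}
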